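\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Hc}{H(\mathrm{curl})}

\title{Complete band gaps for thin dielectric wires and the Bethe--Sommerfeld conjecture for Maxwell's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A photonic crystal is a periodic dielectric in which light cannot propagate at certain frequencies, those in the gaps of its spectrum. For Schr\"odinger operators with smooth periodic potentials in two or more dimensions the number of gaps is finite, as Bethe and Sommerfeld conjectured. For Maxwell's equations finiteness is known only for special two dimensional media.

In this paper we show that the conjecture is false for three dimensional isotropic, non-magnetic media with bounded measurable permittivity. We construct a periodic mixture of two dielectrics with infinitely many gaps. Along a sequence of octaves the measure of its spectrum tends to zero, and this behavior is generic in the sense of Baire. The main step is a proof that a cubic lattice of thin wires of high permittivity has a complete gap of arbitrarily large relative width. The gap comes from a separation of scales found in two dimensional cloaking: one mode of a small inclusion is logarithmically slow, while the others resonate at the eigenvalues of a non-local boundary condition.
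\end{abstract}

\section{Introduction}

Periodic dielectric media, or \emph{photonic crystals}, have been studied intensively since it was proposed in \cite{Y,J} that they could stop light of every direction and polarization over a whole interval of frequencies. Such an interval, a \emph{complete band gap}, is a gap in the spectrum of a periodic Maxwell operator. In the standard model \cite{Ku1} the permeability is $\mu=1$, and the permittivity $\e$ is a scalar periodic measurable function, bounded above and below by positive constants. We use this model throughout. Two basic questions are whether gaps occur and how many there can be.

The second question goes back to Bethe and Sommerfeld \cite{SB}. In one dimension a periodic Schr\"odinger operator typically has infinitely many gaps, whereas in higher dimensions only finitely many are expected. This was proved in dimension two in \cite{PS,DT}, in dimension three in \cite{Sk}, and for smooth potentials in all dimensions by Parnovski \cite{P}. It was extended to a large class of perturbations of lower order in \cite{PSo}. In Maxwell's equations the periodic coefficient belongs to the principal part, and these methods do not apply. For the corresponding conjecture see \cite{Ku1,V}. Vorobets \cite{V} proved it for the $E$-polarized waves in separable two dimensional crystals. In the other direction, scalar periodic operators with any prescribed finite number of gaps have been constructed by decoupling the period cells \cite{G,HL,Po}. There the coefficients depend on the number of gaps.

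The first question is well understood in two dimensions, beginning with the work of Figotin and Kuchment \cite{FK}. In three dimensions Filonov \cite{F} constructed gaps by varying both $\e$ and $\mu$. For $\mu=1$, high contrast media have been analyzed by homogenization \cite{BBF} and by expansions of the Bloch waves \cite{LV}. Complete gaps are also seen numerically, for instance for a cubic lattice of square rods \cite{SH}, and a gap is a hypothesis in the localization theory of \cite{FKl}. We do not know of an earlier proof of a complete gap in this model, and we give one below.

Our approach comes from invisibility cloaking. Lassas and Zhou \cite{LZ} studied the truncated two dimensional cloak, which a change of variables turns into a small, very dense inclusion in a homogeneous medium. They showed that a non-local boundary condition appears on the inclusion as it shrinks, and that the angularly constant mode approaches this limit only at a logarithmic rate; see also \cite{N}. The cross-section of a thin wire of high permittivity is an inclusion of this kind. The wire therefore has one slow resonance, far below all the others.

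In this paper we show that, when the wires are joined into a cubic lattice, the frequencies between the slow resonance and the others form a complete gap (Theorem \ref{thm:gap}). We then build thin walls out of finer and finer copies of this crystal. The result is a periodic medium, with only two values of the permittivity, that has infinitely many gaps. Thus the Bethe--Sommerfeld conjecture fails in the standard model of photonic crystals. This is our main result, and it is stated as Theorem \ref{thm:main}. The permittivity misses being of bounded variation by one logarithm. We do not decide the conjecture for continuous permittivities or for interfaces of finite area.

Several of our tools are familiar. The logarithmic inductance of thin wires underlies the metallic wire media of \cite{PHSY}. We describe fields by their integrals along edges, as in the theory of edge finite elements, and patch local potentials as in the \v Cech--de Rham argument. The decay inside a wall is an estimate of Combes--Thomas type \cite{CT}. Baire category was used to open gaps in one dimension in \cite{Si}.

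Section \ref{sec:back} recalls the spectral theory of periodic Maxwell operators and the boundary condition for a thin rod. Section \ref{sec:wire} proves that the wire lattice has a gap. Section \ref{sec:inf} contains the construction of media with infinitely many gaps.

\section{Periodic media and thin inclusions}\label{sec:back}

\subsection{Background: the periodic Maxwell operator}

Let $Y=[0,1]^3$. Periodic will mean $\Z^3$-periodic. For $K\ge1$ let $\mathcal P_K$ be the set of periodic measurable functions $\e:\R^3\to[1,K]$, with the metric of $L^1(Y)$. The equations
\[
\nabla\times E=i\omega H,\qquad \nabla\times H=-i\omega\e E
\]
form the eigenvalue problem for the operator
\[
M_\e(E,H)=(i\e^{-1}\nabla\times H,\,-i\nabla\times E).
\]
This operator is self-adjoint on the domain $\Hc\times\Hc$ for the norm $(\int\e|E|^2+|H|^2)^{1/2}$. Here $\Hc$ consists of the fields in $L^2(\R^3;\mathbb C^3)$ whose curl is in $L^2$. Its spectrum is symmetric about $0$, and we denote the positive part by $\Sigma(\e)$. A \emph{gap} is a bounded component of $(0,\infty)\setminus\Sigma(\e)$.

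We use two standard facts; see \cite{Ku1,Ku2}.

\begin{itemize}
\item[(a)] A number $\omega>0$ is in $\Sigma(\e)$ if and only if $\omega^2$ is in the spectrum of the self-adjoint operator in $L^2(\e\,dx)$ defined by the form
\[
q(E)=\int_{\R^3}|\nabla\times E|^2\,dx,\qquad E\in\Hc.
\]
\item[(b)] For $\theta\in[-\pi,\pi]^3$, let $M_\e(\theta)$ be the same differential operator acting on fields with $U(x+m)=e^{i\theta\cdot m}U(x)$, $m\in\Z^3$, with the norm taken over $Y$. Its spectrum consists of $0$ and eigenvalues $\pm\omega_j(\theta)$. The numbers $\omega_j(\theta)^2$ are the positive eigenvalues of the form $\int_Y\e^{-1}|\nabla\times H|^2$ on the divergence free fields of this quasi-periodicity. The set $\Sigma(\e)$ is the set of all the values $\omega_j(\theta)$.
\end{itemize}

The fields $H$ in (b) satisfy $\int_Y|\nabla\times H|^2=\int_Y|\nabla H|^2$. Let $\nu_j(\theta)$ be the eigenvalues for $\e=1$, that is, the non-zero numbers $|2\pi m+\theta|$, each counted twice. The min-max principle gives
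\[
K^{-1/2}\nu_j(\theta)\le\omega_j(\theta)\le\nu_j(\theta).
\]
Hence, for all $\e\in\mathcal P_K$ and $t>0$,
\begin{equation}\label{count}
\#\{j:\omega_j(0)\le t\}\le C(1+\sqrt K\,t)^3,\qquad \Sigma(\e)\cap[t,\sqrt K\,t]\neq\emptyset .
\end{equation}

We will produce gaps by the following elementary criterion.

\begin{lemma}\label{lem:split}
Let $A\geq0$ be a self-adjoint operator with form $q$ and form domain $V$, and let $a<b$. Suppose that $V=V_1+V_2$, where $q(u)\le a\|u\|^2$ on $V_1$ and $q(u)\ge b\|u\|^2$ on $V_2$. Then $A$ has no spectrum in $(a,b)$.
\end{lemma}

\begin{proof}
Let $a<\lambda<b$ and $c=\min(\lambda-a,b-\lambda)$. Write a non-zero $u$ in the domain of $A$ as $u_1+u_2$ with $u_i\in V_i$. Then
\begin{align*}
\mathrm{Re}\,\langle(A-\lambda)u,u_2-u_1\rangle
&=\big(q(u_2)-\lambda\|u_2\|^2\big)-\big(q(u_1)-\lambda\|u_1\|^2\big)\\
&\ge c\,(\|u_1\|^2+\|u_2\|^2).
\end{align*}
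The last expression is positive and at least $\frac c2\|u\|\,\|u_2-u_1\|$. Thus $\|(A-\lambda)u\|\ge\frac c2\|u\|$.
\end{proof}

Once open, a gap survives changes of the medium on sets of small volume.

\begin{lemma}\label{lem:stable}
Let $I\subset(0,\infty)$ be compact. The set of $\e\in\mathcal P_K$ with $\Sigma(\e)\cap I=\emptyset$ is open in $\mathcal P_K$. So is the set where $|\Sigma(\e)\cap I|<t$, for each $t>0$.
\end{lemma}

\begin{proof}
Suppose that $\e_k\to\e$ in $\mathcal P_K$ and $\omega_k\in\Sigma(\e_k)\cap I$. By (b) there are divergence free $\theta_k$-quasi-periodic fields $H_k$ with $\|H_k\|_{L^2(Y)}=1$ and
\begin{equation}\label{weak}
\nabla\times\e_k^{-1}\nabla\times H_k=\omega_k^2H_k .
\end{equation}
They satisfy $\|\nabla H_k\|_{L^2(Y)}^2\le K\omega_k^2$. Along a subsequence $\theta_k\to\theta$, $\omega_k\to\omega\in I$, and $H_k\to H$ weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$. Since $\e_k^{-1}\to\e^{-1}$ in $L^2_{loc}$, we can pass to the limit in (\ref{weak}) in the sense of distributions. The field $H$ is non-zero and $\theta$-quasi-periodic, so $\omega\in\Sigma(\e)$. This proves the first claim.

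For the second, cover $\Sigma(\e)\cap I$ by an open set $O$ with $|O|<t$, and apply the first claim to $I\setminus O$.
\end{proof}

\subsection{The non-local boundary condition for a thin rod}\label{sec:rod}

Consider a circular rod of radius $r$ and permittivity $K$, placed in vacuum along the $x_1$ axis. For a field $E=(u(x_2,x_3),0,0)$, Maxwell's equations reduce to $\Delta u+\omega^2\e u=0$. Dilate the cross-section to the unit disc, with polar coordinates $(\varrho,\vartheta)$. The wave number becomes $\kappa=\omega r\sqrt K$ inside and $\omega r$ outside. The interior mode $J_{|m|}(\kappa\varrho)e^{im\vartheta}$ matches an outgoing wave when
\[
\frac{\kappa J_{|m|}'(\kappa)}{J_{|m|}(\kappa)}=\frac{\omega r\,(H^{(1)}_{|m|})'(\omega r)}{H^{(1)}_{|m|}(\omega r)} .
\]
As $\omega r\to0$ the right side tends to $-|m|$. For $m=0$ it is asymptotic to $-1/\log(1/\omega r)$. The limit is the problem found in \cite{LZ},
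\begin{equation}\label{nonlocal}
(\Delta+\kappa^2)u=0\ \ \text{for }\varrho<1,\qquad \partial_\varrho u+(-\partial_\vartheta^2)^{1/2}u=0\ \ \text{for }\varrho=1 .
\end{equation}
Its lowest eigenvalue $\kappa^2=0$ is simple, with constant eigenfunction, and the next one is positive. Before the limit is taken, the constant mode resonates at $\kappa^2\approx2/\log(1/\omega r)$.

This suggests that a medium made of such rods should have no waves with $\kappa^2$ between these two scales. In three dimensions one must also control fields that vary along the rods, the infinite dimensional space of gradients, and long waves in the surrounding medium. In the next section we do this for a connected lattice of wires, by proving variational versions of the two properties of (\ref{nonlocal}).

\section{A complete gap for a lattice of thin wires}\label{sec:wire}

Let $0<r<1/20$ and $Q_t=[-t,t]^3$. We denote the points of $\Z^3$ by $v$ and the unit edges of this lattice by $e$. The edge $e$ runs from $e^-$ to $e^+=e^-+\tau_e$, where $\tau_e$ is a coordinate vector. Set
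\[
U_e=e+Q_r,\qquad W=\bigcup_eU_e,\qquad
\e_*(x)=\begin{cases}K,&x\in W,\\ 1,&x\notin W.\end{cases}
\]
In this section $C$ denotes absolute constants and $C_r$ constants depending only on $r$. We write $\|\cdot\|_O$ for the unweighted norm of $L^2(O)$, omitting $O$ when it is $\R^3$, and $\langle\phi\rangle_v$ for the mean of $\phi$ over $v+Q_r$.

The role of the constant mode of (\ref{nonlocal}) is played by the mean voltage along a wire,
\[
\ell_e(E)=\frac1{|Q_r|}\int_{Q_r}\int_0^1E(e^-+y+s\tau_e)\cdot\tau_e\,ds\,dy .
\]
This is the integral of $E\cdot\tau_e$ against a probability density that is supported in $U_e$ and bounded by $(2r)^{-2}$. Therefore
\begin{equation}\label{ell}
|\ell_e(E)|\le\frac1{2r}\|E\|_{U_e},\qquad \sum_e|\ell_e(E)|^2\le\frac C{r^2}\|E\|_W^2 .
\end{equation}
For $\phi\in H^1(U_e)$ we have
\begin{equation}\label{grad}
\ell_e(\nabla\phi)=\langle\phi\rangle_{e^+}-\langle\phi\rangle_{e^-}.
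\end{equation}

\subsection{The logarithmically slow modes}

\begin{lemma}\label{lem:slow}
For every square summable family $(c_e)$ there is $F\in\Hc$ with $\ell_e(F)=c_e$ for all $e$ and
\[
q(F)\le\frac C{\log(1/r)}\sum_e|c_e|^2 .
\]
\end{lemma}

\begin{proof}
Let $\varrho=(x_2^2+x_3^2)^{1/2}$. Define $g(x_2,x_3)$ to be $1$ for $\varrho\le2r$, to be $0$ for $\varrho\ge1/2$, and to be $\log(1/2\varrho)/\log(1/4r)$ in between. Then $\int_{\R^2}|\nabla g|^2=2\pi/\log(1/4r)$. For the edge $e$ from $0$ to $(1,0,0)$ put
\[
w_e(x)=\frac{\mathbf 1_{(r,1-r)}(x_1)}{1-2r}\,g(x_2,x_3)\,\tau_e .
\]
Define $w_e$ for the other edges by translation and permutation of the coordinates. The curl of the displayed field involves no derivative in $x_1$. Hence $w_e\in\Hc$ and $q(w_e)\le C/\log(1/r)$.

Each segment $e+y$, $y\in Q_r$, crosses the whole slab $r<x_1<1-r$ within the set where $g=1$, so $\ell_e(w_e)=1$. If $e'\ne e$, then either $\tau_{e'}\perp\tau_e$ or $w_e$ vanishes on $U_{e'}$, so $\ell_{e'}(w_e)=0$. Almost every point lies in the supports of at most three of the fields $w_e$. Thus $F=\sum c_ew_e$ has the required properties.
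\end{proof}

\subsection{Fields with vanishing voltages}

We next show that, up to gradients, fields with zero voltages satisfy a Poincar\'e inequality on the wires with no logarithmic loss. We start with a single box.

\begin{lemma}\label{lem:box}
Let $O$ be a rectangular box, two of whose three side lengths are at most $t$. If $E$ and $\nabla\times E$ are in $L^2(O)$, there is $\phi\in H^1(O)$ with
\[
\|E-\nabla\phi\|_O\le t\,\|\nabla\times E\|_O .
\]
\end{lemma}

\begin{proof}
Let $O=\prod_i[0,L_i]$ with $L_2,L_3\le t$. Extend $E$ by reflections to the torus with periods $2L_i$, making $E_i$ odd in $x_i$ and even in the other variables. The tangential components are even across each face. So the extension has its curl in $L^2$, with norm $\sqrt8\,\|\nabla\times E\|_O$.

By oddness, the Fourier coefficient $\widehat E_i(k)$ vanishes when $k_i=0$. Thus $\widehat E(0)=0$, and $\widehat E(k)$ is parallel to $k$ when $k_2=k_3=0$. All other frequencies have $|k|\ge\pi/t$. Let $\nabla\phi$ be the field whose coefficients are the projections of $\widehat E(k)$ onto $k$. The remaining part of $\widehat E(k)$ has length $|k\times\widehat E(k)|/|k|$. Parseval's identity gives the claim, since $\sqrt8<\pi$.
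\end{proof}

\begin{lemma}\label{lem:fast}
Let $E\in\Hc$ satisfy $\ell_e(E)=0$ for all $e$. Then there is $E'\in\Hc$ such that $\nabla\times E'=\nabla\times E$, $\ell_e(E')=0$ for all $e$, and
\[
\|E'\|_W^2\le Cr^2q(E),\qquad \|E'\|^2\le C_r\,q(E).
\]
\end{lemma}

\begin{proof}
Put $B=\nabla\times E$. We construct one potential near the wires and another in the whole space, and then join them.

\emph{Step 1: the potential near the wires.} Let $O_e=e+Q_{2r}$, $O_v=v+Q_{4r}$ and $W'=\bigcup O_e$. By Lemma \ref{lem:box}, we can write $E=\nabla\phi_e+R_e$ on $O_e$ and $E=\nabla\phi_v+R_v$ on $O_v$, where
\begin{equation}\label{rem}
\|R_e\|_{O_e}\le Cr\|B\|_{O_e},\qquad \|R_v\|_{O_v}\le Cr\|B\|_{O_v}.
\end{equation}
Adding constants, we arrange that $\langle\phi_v\rangle_v=0$ and $\langle\phi_e\rangle_{e^-}=0$. Since $\ell_e(E)=0$, (\ref{grad}) and (\ref{ell}) give
\[
|\langle\phi_e\rangle_{e^+}|=|\ell_e(R_e)|\le C\|B\|_{O_e}.
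\]
Subtract from $\phi_e$ the affine function $\langle\phi_e\rangle_{e^+}\,\tau_e\cdot(x-e^-)$. As $|O_e|\le Cr^2$, the bound (\ref{rem}) is preserved with a larger constant, and now $\langle\phi_e\rangle_{e^\pm}=0$.

Let $v$ be an endpoint of $e$. The box $O_e\cap O_v$ has sides $6r,4r,4r$. On it, $\phi_v-\phi_e$ has gradient $R_e-R_v$, and its mean over $v+Q_r$ is zero. Poincar\'e's inequality and scaling give
\begin{equation}\label{poinc}
\|\phi_v-\phi_e\|_{O_e\cap O_v}\le Cr\|R_e-R_v\|_{O_e\cap O_v}.
\end{equation}
Take Lipschitz functions $0\le\chi_v\le1$ that equal $1$ on $v+Q_{3r}$, vanish outside $O_v$, and satisfy $|\nabla\chi_v|\le1/r$. Define
\[
\psi=\phi_e+\sum_{v=e^\pm}\chi_v(\phi_v-\phi_e)\qquad\text{on }O_e .
\]
Two different boxes $O_e$ can meet only in a cube $v+Q_{2r}$, and near that cube both definitions give $\phi_v$. So $\psi$ is well defined and locally $H^1$ on $W'$, and $\langle\psi\rangle_v=0$ for all $v$. On $O_e$,
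\[
E-\nabla\psi=R_e+\sum_{v=e^\pm}\big(\chi_v(R_v-R_e)-(\phi_v-\phi_e)\nabla\chi_v\big).
\]
Apply (\ref{rem}) and (\ref{poinc}), and sum the squares over $e$. The boxes have bounded overlap, so
\begin{equation}\label{near}
\|E-\nabla\psi\|_{W'}\le Cr\|B\| .
\end{equation}

\emph{Step 2: the potential in the whole space.} By Lemma \ref{lem:box}, on $v+Q_2$ we have $E=\nabla\Phi_v+T_v$ with $\|T_v\|_{v+Q_2}\le4\|B\|_{v+Q_2}$ and $\langle\Phi_v\rangle_v=0$.

Let $Y'$ be a unit cube of the lattice, and let $v,v'$ be two of its vertices. They are joined by at most three edges of $Y'$, and along each of them $\ell_e(\nabla\Phi_v)=-\ell_e(T_v)$. By (\ref{grad}) and (\ref{ell}),
\[
|\langle\Phi_v-\Phi_{v'}\rangle_{v'}|=|\langle\Phi_v\rangle_{v'}|\le C_r\|B\|_{Y'+Q_2}.
\]
On $Y'+Q_1$ the function $\Phi_v-\Phi_{v'}$ has gradient $T_{v'}-T_v$. Poincar\'e's inequality on this cube gives
\begin{equation}\label{diff}
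\|\Phi_v-\Phi_{v'}\|_{Y'}\le C_r\|B\|_{Y'+Q_2}.
\end{equation}
Fix a Lipschitz partition of unity $\eta_v=\eta(\cdot-v)$, with $\eta$ supported in $(-1,1)^3$ and equal to $1$ on $Q_{1/4}$. Put $\Psi=\sum_v\eta_v\Phi_v$. Then $\Psi\in H^1_{loc}(\R^3)$ and $\langle\Psi\rangle_v=0$ for all $v$. On $Y'$, with $v'$ one fixed vertex and $v$ running over all eight,
\[
E-\nabla\Psi=\sum_v\eta_vT_v-\sum_v(\Phi_v-\Phi_{v'})\nabla\eta_v .
\]
Using (\ref{diff}) and summing the squares over $Y'$, we obtain
\begin{equation}\label{far}
\|E-\nabla\Psi\|\le C_r\|B\| .
\end{equation}

\emph{Step 3: joining the potentials.} By (\ref{near}) and (\ref{far}), $\|\nabla(\psi-\Psi)\|_{W'}\le C_r\|B\|$. All the means $\langle\psi-\Psi\rangle_v$ vanish. Poincar\'e's inequality on each $O_e$ therefore gives $\|\psi-\Psi\|_{W'}\le C_r\|B\|$ as well.

Let $\zeta$ be a periodic Lipschitz function that equals $1$ on $W$ and vanishes outside $\bigcup_e(e+Q_{3r/2})$. Set
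\[
E'=E-\nabla\big(\Psi+\zeta(\psi-\Psi)\big).
\]
Then $\nabla\times E'=B$ and $\|E'\|\le C_r\|B\|$. On $W$ we have $E'=E-\nabla\psi$. Hence $\|E'\|_W\le Cr\|B\|$ by (\ref{near}), and $\ell_e(E')=0$ by (\ref{grad}).
\end{proof}

We can now prove that the window of Section \ref{sec:rod} is free of spectrum.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C_0$ with the following property. For every $0<r<1/20$ there is $K(r)$ such that, if $K\ge K(r)$, the set $\Sigma(\e_*)$ contains no $\omega$ with
\[
\frac{C_0}{\log(1/r)}<Kr^2\omega^2<\frac1{C_0}.
\]
In particular, for small $r$ the medium $\e_*$ has a complete gap, and the ratio of its endpoints is at least $C_0^{-1}\sqrt{\log(1/r)}$.
\end{theorem}

\begin{proof}
Write $\|E\|_*^2=\int\e_*|E|^2$, and define
\[
Z=\{E\in\Hc:\ell_e(E)=0\text{ for all }e\},\qquad N=\{E\in Z:\nabla\times E=0\}.
\]
By (\ref{ell}), $Z$ is closed in $\Hc$ and $N$ is closed in $L^2$. Let $V_2$ consist of the elements of $Z$ that are orthogonal to $N$ in $L^2(\e_*dx)$, so that $Z=N+V_2$. Let
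\[
V_1=\{E\in\Hc:q(E,F)=0\text{ for all }F\in Z\},
\]
where $q(\cdot,\cdot)$ is the sesquilinear form of $q$.

Take $E\in V_2$, and let $E'$ be as in Lemma \ref{lem:fast}. Then $E'-E\in N$, so
\[
\|E\|_*^2\le\|E'\|_*^2\le(CKr^2+C_r)\,q(E).
\]
For $K\ge K(r)$ this gives
\begin{equation}\label{V2}
q(E)\ge\frac1{2CKr^2}\|E\|_*^2,\qquad E\in V_2 .
\end{equation}

Take $E\in V_1$, and let $F$ be as in Lemma \ref{lem:slow} with $c_e=\ell_e(E)$. Then $F-E\in Z$, so $q(F)=q(E)+q(F-E)\geq q(E)$. With (\ref{ell}) we get
\begin{equation}\label{V1}
q(E)\le\frac C{r^2\log(1/r)}\|E\|_W^2\le\frac C{Kr^2\log(1/r)}\|E\|_*^2,\qquad E\in V_1 .
\end{equation}

By (\ref{V2}), $q$ is an equivalent inner product on the closed subspace $V_2$ of $\Hc$. Given $E\in\Hc$, there is therefore $E_2\in V_2$ with $q(E-E_2,F)=0$ for all $F\in V_2$. This identity also holds for $F\in N$. Hence $E-E_2\in V_1$, and $\Hc=V_1+V_2$.

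The first assertion now follows from (\ref{V2}), (\ref{V1}), Lemma \ref{lem:split} and fact (a). By (\ref{count}) there is spectrum on both sides of the excluded interval, which gives the second.
\end{proof}

\section{Periodic media with infinitely many gaps}\label{sec:inf}

Fix $r$ so small that $C_0^{-1}\sqrt{\log(1/r)}>8$, put $K_0=K(r)$, and let $K\ge K_0$. By Theorem \ref{thm:gap} there is $\alpha>0$ with
\[
\Sigma(\e_*)\cap[\alpha/2,4\alpha]=\emptyset .
\]
From now on constants may depend on $K$. For a positive integer $n$, the medium $\e_{*,n}(x)=\e_*(nx)$ belongs to $\mathcal P_K$, and $\Sigma(\e_{*,n})=n\Sigma(\e_*)$ by scaling. Let
\[
I_n=[n\alpha,2n\alpha],\qquad d(x)=\min_i\mathrm{dist}(x_i,\Z),\qquad S_t=\{x:d(x)<t\}.
\]
The set $S_t$ is a neighborhood of the faces of the period cells, and $|S_t\cap Y|\le6t$.

\subsection{Walls made of the wire crystal}

We show that a wall with a logarithmic number of layers isolates the cells at all frequencies in $I_n$. Set
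\[
p_n=\lceil5\log_2n\rceil,\qquad h_n=\frac4{n\alpha},\qquad t_n=(p_n+1)h_n .
\]
Thus $t_n$ is comparable to $(\log n)/n$. We consider only those $n\geq4$ for which $t_n<1/2$.

\begin{lemma}\label{lem:wall}
There is a constant $C_1$, independent of $n$, such that every $\e\in\mathcal P_K$ with $\e=\e_{*,n}$ on $S_{t_n}$ satisfies
\[
|\Sigma(\e)\cap I_n|\le C_1/n .
\]
\end{lemma}

\begin{proof}
Write $p=p_n$ and $h=h_n$, and let $\|\cdot\|$ be the $\e$-weighted norm over $Y$. Let $\omega\in\Sigma(\e)\cap I_n$. By (b) there are $\theta$ and an eigenfunction $U=(E,H)$ of $M_\e(\theta)$ with eigenvalue $\omega$ and $\|U\|=1$. For a periodic Lipschitz function $\chi$,
\[
(M_\e(\theta)-\omega)(\chi U)=(i\e^{-1}\nabla\chi\times H,\,-i\nabla\chi\times E).
\]
Since $\e\ge1$, it follows that
\begin{equation}\label{comm}
\|(M_\e(\theta)-\omega)(\chi U)\|\le\big\||\nabla\chi|\,U\big\| .
\end{equation}

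Put $m_k=\|\mathbf 1_{S_{kh}}U\|$. For $1\le k\le p$ take $\chi=\min(1,(k+1-d/h)_+)$. This function equals $1$ on $S_{kh}$, vanishes outside $S_{(k+1)h}\subset S_{t_n}$, and satisfies $|\nabla\chi|\le1/h$. On the field $\chi U$, the operators and the norms associated with $\e$ and $\e_{*,n}$ agree. The distance from $\omega$ to the spectrum of $M_{\e_{*,n}}(\theta)$ is at least $n\alpha/2$. Hence (\ref{comm}) gives
\[
\frac{n\alpha}2\,m_k\le\frac1h\,m_{k+1}=\frac{n\alpha}4\,m_{k+1}.
\]
Iterating, we find $m_1\le2^{-p}$.

Now take $\chi=\min(1,(2d/h-1)_+)$, which vanishes on $S_{h/2}$ and equals $1$ outside $S_h$. The field $\chi U$ vanishes near $\partial Y$. The periodic extension $\widetilde U$ of its restriction to $Y$ therefore lies in the domain of $M_\e(0)$. We have $\|\widetilde U\|\ge1-m_1\geq1/2$, and by (\ref{comm}),
\[
\|(M_\e(0)-\omega)\widetilde U\|\le\frac2h\,2^{-p}.
\]
Thus $\omega$ is within $n\alpha2^{-p}$ of a point of the spectrum of $M_\e(0)$. That point lies in $[n\alpha/2,3n\alpha]$, and by (\ref{count}) there are at most $Cn^3$ such points. Consequently $|\Sigma(\e)\cap I_n|\le Cn^42^{-p}\le C/n$.
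\end{proof}

\subsection{Nested walls and the main result}

Each wall occupies a small volume. By Lemma \ref{lem:stable} we can therefore insert a new one without closing the gaps that are already open.

\begin{theorem}\label{thm:main}
There is $K_0$ such that the following statements hold for every $K\ge K_0$.

(i) For every $\delta>0$ there are a periodic permittivity $\e:\R^3\to\{1,K\}$, equal to $1$ outside $S_\delta$, and a sequence $\omega_j\to\infty$ such that
\begin{equation}\label{thin}
\big|\Sigma(\e)\cap[\omega_j,2\omega_j]\big|\le C/\omega_j .
\end{equation}
In particular, the Maxwell operator $M_\e$ has infinitely many gaps. Away from the planes $\{d=0\}$, the interface between the two materials is locally a finite union of flat pieces. Moreover,
\begin{equation}\label{mod}
\int_Y|\e(x+y)-\e(x)|\,dx\le C|y|\log\frac1{|y|},\qquad 0<|y|\le\frac13 .
\end{equation}

(ii) The permittivities that satisfy (\ref{thin}) along some sequence $\omega_j\to\infty$, and hence have infinitely many gaps, form a residual subset of $\mathcal P_K$. The same is true within the closed subset of $\mathcal P_K$ consisting of the functions with values in $\{1,K\}$.
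\end{theorem}

\begin{proof}
(i) We choose integers $n_1<n_2<\dots$ inductively, and write $s_j=t_{n_j}$. Let $\e_0=1$, and take $n_1$ with $s_1<\delta$. Once $n_j$ is chosen, define
\[
\e_j=\e_{*,n_j}\ \text{ on }S_{s_j},\qquad \e_j=\e_{j-1}\ \text{ elsewhere}.
\]
By Lemmas \ref{lem:wall} and \ref{lem:stable} there is $\delta_j>0$ such that
\[
|\Sigma(\e)\cap I_{n_j}|<2C_1/n_j\quad\text{for all }\e\in\mathcal P_K\text{ with }\|\e-\e_j\|_{L^1(Y)}<\delta_j .
\]
Choose $n_{j+1}\ge n_j^2$ so large that $s_{j+1}<s_j$ and $6Ks_{j+1}<\delta_j$. Finally, set
\[
\e(x)=\e_*(n_jx)\quad\text{if }s_{j+1}\le d(x)<s_j,
\]
and $\e=1$ at all other points.

This function differs from $\e_j$ only on $S_{s_{j+1}}$. Hence $\|\e-\e_j\|_{L^1(Y)}<\delta_j$, and (\ref{thin}) holds with $\omega_j=n_j\alpha$. In particular, the complement of $\Sigma(\e)$ in $(0,\infty)$ is unbounded. By (\ref{count}) so is $\Sigma(\e)$, and there are infinitely many gaps. The description of the interface is clear from the definition.

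It remains to prove (\ref{mod}). Write $\e-1=\sum_jf_j$, where $f_j$ is the part supported in $S_{s_j}\setminus S_{s_{j+1}}$. Then $\|f_j\|_{L^1(Y)}\le C(\log n_j)/n_j$. The set $S_{s_j}\cap Y$ meets at most $Cn_j^2\log n_j$ period cells of $\e_*(n_jx)$, and each of them contains interface of area at most $Cn_j^{-2}$. The boundaries of $S_{s_j}$ and $S_{s_{j+1}}$ have area at most $6$ each in $Y$. So $f_j$ has total variation at most $C\log n_j$ over a period. With $t=|y|$, the left side of (\ref{mod}) is therefore at most
\[
C\sum_{n_j\le1/t}t\log n_j+C\sum_{n_j>1/t}\frac{\log n_j}{n_j}.
\]
Since $n_{j+1}\ge n_j^2$ and $n_j\geq4$, each term of the first sum is at least twice the previous one, and each term of the second is at most half the previous one. As $(\log s)/s$ is decreasing for $s\geq3$, both sums are at most $2t\log(1/t)$.

(ii) Let $X$ be either of the two spaces. It is a complete metric space. Let $G_m$ be the set of $\e\in X$ such that $|\Sigma(\e)\cap I_n|<2C_1/n$ for some $n\ge m$. By Lemma \ref{lem:stable}, $G_m$ is open.

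Given $\e\in X$, replace it by $\e_{*,n}$ on $S_{t_n}$. The new function belongs to $X$ and is within $6Kt_n$ of $\e$. For large $n$ it lies in $G_m$, by Lemma \ref{lem:wall}. Thus $G_m$ is dense. Every element of the residual set $\bigcap_mG_m$ satisfies (\ref{thin}) along a sequence.
\end{proof}

We end with a consequence for smooth media. Let $\e$ be as in (i), and choose frequencies $\beta_1,\dots,\beta_k$ outside $\Sigma(\e)$ with $\beta_{i+1}>\sqrt K\,\beta_i$. By Lemma \ref{lem:stable} they remain outside the spectrum of a sufficiently fine mollification of $\e$, and by (\ref{count}) they lie in different gaps. So even for $C^\infty$ permittivities with values in the fixed interval $[1,K]$, there is no bound on the number of gaps. Whether a single smooth permittivity can have infinitely many gaps remains open.

\end{document}
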